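\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\LF}{\mathrm{LF}}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{Unitary boundary conditions for Liouville quantum gravity on the annulus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which of the conformal boundary conditions predicted for Liouville theory define a positive measure on random surfaces. These boundary conditions, the Cardy states or FZZT and ZZ branes, are labelled by a highest weight $\Delta$ of the Virasoro algebra. The Liouville action only produces those with $\Delta\geq\frac12+\frac{\gamma^2}{16}$. For all $\gamma\in(0,2)$ we show that the Liouville measures of the annulus and of the disk extend to entire functions of $\Delta$, and that they are positive if and only if $\Delta\geq0$, that is, if and only if the Virasoro representation is unitary. For $0<\Delta<\frac12+\frac{\gamma^2}{16}$ the measure is the sum of an ordinary path integral and of a new conformally invariant measure carried by surfaces of infinite area. The proof cuts off the whole boundary with many small SLE curves, which moves the dependence on $\Delta$ into an explicit scalar weight.
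\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the boundary conditions that can be imposed on Liouville theory when it is viewed as a measure on random fields. The theory goes back to Polyakov \cite{Pol} and was given a probabilistic meaning on the sphere in \cite{DKRV}. Boundaries were treated for the disk in \cite{HRV}, for the annulus by Remy \cite{Remy}, and in general in \cite{Wu1}. The boundary theory has since been solved. Its structure constants were computed in \cite{RZ,ARS1,ARSZ}, and the conformal bootstrap was carried out on the annulus in \cite{Wu2} and on general bordered surfaces in \cite{GRVW,GRW}. The law of the random modulus of the annulus was found in \cite{ARS2}.

In all of these works the boundary condition comes from the action. One starts from a Gaussian free field (GFF) with Neumann boundary conditions and weights it by
\begin{equation}\label{weight}
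e^{-\mu A-\mu_\partial L},
\end{equation}
where $A=\int e^{\gamma\phi}$ is the area and $L=\oint e^{\gamma\phi/2}$ is the boundary length. It is pointed out in \cite{Remy} that other natural choices, such as a Dirichlet condition, are not compatible with the conformal symmetry. One may ask whether the weights \eqref{weight} are the only possibility.

Conformal field theory predicts a longer list. Throughout the paper we fix $\gamma\in(0,2)$ and $\mu>0$, and we set
\[
Q=\frac\gamma2+\frac2\gamma,\qquad \theta=\frac{\pi\gamma^2}{4},\qquad \mu_*=\sqrt{\frac{\mu}{\sin\theta}} .
\]
According to Cardy \cite{Cardy}, there should be one boundary state for each highest weight representation of the Virasoro algebra, here of central charge $c_L=1+6Q^2$. For Liouville theory these states were found by Fateev, Zamolodchikov and Zamolodchikov \cite{FZZ} and by Teschner \cite{Tes1}. The state with parameter $s\in\C$ has boundary cosmological constant and highest weight
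\begin{equation}\label{param}
\mu_\partial=\mu_*\cos s,\qquad \Delta(s)=\frac{Q^2}{4}-\frac{s^2}{\pi^2\gamma^2}=\frac{(\pi+\theta)^2-s^2}{\pi^2\gamma^2}.
\end{equation}
The degenerate representations give the ZZ states of \cite{ZZ}. As observed by Martinec \cite{Martinec}, these are the differences of the states with parameters $m\pi+n\theta$ and $m\pi-n\theta$, for integers $m,n\geq1$. Since $c_L>1$, the representation of weight $\Delta(s)$ is unitary exactly when $\Delta(s)\geq0$, that is, when $s$ belongs to
\[
\mathcal U=i\R\,\cup\,[-\pi-\theta,\pi+\theta].
\]

The weights \eqref{weight} cannot account for all of $\mathcal U$. When $s$ crosses $\pi$, the value of $\mu_\partial$ reaches $-\mu_*$ and turns back. The parameters $\pi-u$ and $\pi+u$ thus have the same action but label different states. The states on this second sheet have long been used in string theory \cite{Tes2,Martinec,SS}, where they are defined by analytic continuation of exact formulas. There is no a priori reason for such a continuation to remain positive, and we know of no probabilistic interpretation of the range $\pi<s<\pi+\theta$ in the literature.

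Our main result, Theorem \ref{main}, is that
\[
\textit{a Cardy state is a positive measure if and only if its representation is unitary.}
\]
The measure of \cite{Remy} on the annulus extends to an entire function of the parameters $(s,s')$ of the two boundaries, and it is positive exactly on $\mathcal U\times\mathcal U$. Theorem \ref{infinite} describes the new measures. For $0<u<\theta$, the measure with parameter $\pi+u$ is the path integral with parameter $\pi-u$ plus a positive measure under which the area is infinite. The two parts are conformally invariant and have the same conditional laws in the bulk. At $u=\theta$ the second part becomes the $(1,1)$ ZZ state, whose probabilistic study was proposed in \cite{ARS1}. A helpful picture is that of a supercritical branching process: its generating function has two fixed points, one counting the finite trees and the other counting all trees.

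Let us explain why positivity survives the continuation. We remove from the disk $N$ small lenses, bounded by SLE curves independent of the field, which together cover the boundary. By conformal welding \cite{She,DMS,AHS1}, what remains is a Liouville field that does not involve $s$, weighted by
\[
\prod_{j=1}^N z_s(\mu_*\ell_j).
\]
Here the $\ell_j$ are the quantum lengths of the curves and $z_s$ is an explicit functional of Brownian motion in a cone of angle $\theta$. This identity can be continued in $s$. It turns out that $z_{\pi+u}-z_{\pi-u}$ is given by the probability that a Brownian motion with drift never leaves the cone, where the direction of the drift sweeps the cone as $u$ goes from $0$ to $\theta$. The weight is therefore positive up to $s=\pi+\theta$. It remains to show that the lenses disappear as $N\to\infty$.

The paper is organized as follows. Section \ref{background} sets up boundary states and quotes the results that we use: the annulus formula of \cite{Wu2,ARS1} and the welding and mating-of-trees theorems of \cite{AHS1,AHS2,ARS1}. Our lenses are the quantum disks of weight $\gamma^2/2$, which were used in \cite{ARS1} to prove the FZZ formula. In Section \ref{cardy} we construct the continuation, state the two theorems and prove that unitarity is necessary. Section \ref{positivity} proves that it is sufficient and that the new surfaces have infinite area, and identifies annulus partition functions with Virasoro characters. The function $z_s$ is studied in the appendix.

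\section{Boundary states and conformal welding}\label{background}

\subsection{Liouville field on the disk}\label{disk}

Let $X$ be the Neumann GFF on the unit disk $\D$, with covariance $G(z,z')=-\ln(|z-z'||1-z\bar z'|)$. Given distinct points $x=(x_j)$ of $\partial\D$ and weights $\beta=(\beta_j)$ smaller than $Q$, we denote by $\LF^{\beta,x}$ the law of
\[
\phi=X+\sum_j\frac{\beta_j}{2}G(\cdot,x_j)+c,\qquad c\sim e^{(\frac12\sum_j\beta_j-Q)c}\,dc .
\]
This is an infinite measure. We write $\LF$ when $\beta=0$. The bulk and boundary chaos measures are $M_\phi=\lim\epsilon^{\gamma^2/2}e^{\gamma\phi_\epsilon}d^2z$ and $M^\partial_\phi=\lim\epsilon^{\gamma^2/4}e^{\gamma\phi_\epsilon/2}|dz|$, and their total masses are $A$ and $L$. For a conformal map $g$ we set
\[
g^*\phi=\phi\circ g+Q\ln|g'|,\qquad F_g(\phi)=F(g^*\phi).
\]
We use the following standard facts, see \cite{HRV,RZ,AHS2}.
\begin{enumerate}
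\item[(F1)] $A$ and $L$ are finite and positive, $M^\partial_\phi$ has no atoms, and the chaos measures of $g^*\phi$ are the pull-backs of those of $\phi$.
\item[(F2)] $\LF$ is invariant under $g^*$ for every M\"obius map $g$ of $\D$. With insertions, the same holds up to a positive factor once the marked points are moved accordingly.
\item[(F3)] $\LF(d\phi)\prod_{j=1}^NM^\partial_\phi(dx_j)=C(x)\,\LF^{\gamma,x}(d\phi)\,dx$ with $C(x)>0$, where the superscript $\gamma$ means that all weights equal $\gamma$.
\item[(F4)] If all weights equal $\gamma$ and $c=0$, the length of any arc has negative moments of all orders, and $L$ has moments of all orders less than $\frac4{\gamma^2}-1$.
\end{enumerate}

\subsection{Boundary states}\label{states}

We use the radial dynamics of \cite{GKRV}. Write a distribution on the circle as $h=(c,\hat h)$, where $c$ is its mean. Let $\P_{\mathbb T}$ be the centered Gaussian law with covariance $-\ln|e^{i\vartheta}-e^{i\vartheta'}|$, and let $\mathsf m=dc\otimes\P_{\mathbb T}$. Under $\P_h$, let $(h_t)_{t\geq0}$ be the process started from $h$ whose mean $c_t$ is a standard Brownian motion and whose $n$-th Fourier modes are independent Ornstein--Uhlenbeck processes of rate $n$ preserving $\P_{\mathbb T}$. This process is the GFF on the half-cylinder with boundary values $h$, and $\mathsf m$ is reversible for it. If $A_t$ is the area of the cylinder between heights $0$ and $t$, then
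\[
S_tf(h)=\E_h[e^{-\mu A_t}f(h_t)]
\]
is a symmetric semigroup which preserves positivity. It acts boundedly on
\[
\cH=L^2(\mathsf m)\qquad\text{and}\qquad\cK=\cH+L^\infty(dc;L^2(\P_{\mathbb T})).
\]
We write $(f,f')=\int ff'\,d\mathsf m$.

A \emph{boundary state} is a family $B=(B^t)_{t>0}$ of elements of $\cK$ such that $S_{t'}B^t=B^{t+t'}$. It is \emph{positive} if $B^t\geq0$ for all $t$. One should think of $B^t(h)$ as the partition function of a collar of width $t$ along the boundary, given the values $h$ of the field on the inner circle of the collar.

The Neumann GFF is obtained by starting the process from the law $\mathsf m_N$ of $(c,\sqrt2\hat h)$ under $\mathsf m$. Then $h_t$ has a density $n_t(\hat h)$ with respect to $\mathsf m$, and a Gaussian computation gives
\begin{equation}\label{nt}
\int n_t^2\,d\P_{\mathbb T}=\prod_{n\geq1}(1-e^{-4nt})^{-1}.
\end{equation}
For $s\in i\R$ we define $B_s^t$ by
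\begin{equation}\label{pathint}
(B^t_s,f)=\int\mathsf m_N(dh)\,\E_h\big[e^{-\mu A_t-\mu_*\cos(s)L}f(h_t)\big],
\end{equation}
where $L$ is the length of the circle at height $0$. Since $0\leq B_s^t\leq n_t$, this is a positive boundary state. We have $B^t_0\uparrow n_t$ as $c\to-\infty$, so $B_0^t\notin\cH$.

\medskip\noindent\textbf{The annulus.} We identify the annulus of radii $1$ and $\tau$ with the flat cylinder of height $T=\ln\tau$. An \emph{observable} is a bounded measurable function $F$ of $(h_r)_{t\leq r\leq T-t}$, for some $t>0$, which vanishes when $|c_{T/2}|$ is large. Starting the process at height $t$, we set
\begin{equation}\label{annulus}
\langle F\rangle_{B,B'}=\int\mathsf m(dh)\,B^t(h)\,\E\big[Fe^{-\mu(A_{T-t}-A_t)}B'^{\,t}(h_{T-t})\,\big|\,h_t=h\big].
\end{equation}
This does not depend on $t$. Conditioning on $h_{T/2}$ shows that it is a continuous bilinear function of $(B^t,B'^{\,t})\in\cK^2$. For the states \eqref{pathint} it is the measure of \cite{Remy} in the cylinder metric, up to a factor depending on $T$, as one checks mode by mode.

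\medskip\noindent\textbf{The disk.} Fix a smooth radial probability density $\chi$ supported in $\frac12\D$ and let $E_M=\{|\int\phi\chi|\leq M\}$. An \emph{observable} is a bounded measurable function of the restriction of $\phi$ to a compact subset of $\D$, which vanishes outside some $E_M$. It is \emph{continuous} if it is a continuous function of finitely many integrals of $\phi$ against test functions.

Let $\D_t=e^{-t}\D$. Under the measure $R_t$, we sample $h$ from $e^{-Qc-Q^2t/2}\mathsf m(dh)$ and let $\phi$ be a GFF in $\D_t$ with boundary values $h+Qt$. For $t$ small we set
\begin{equation}\label{diskdef}
\langle F\rangle_B=R_t\big[B^t(h)\,e^{-\mu M_\phi(\D_t)}F(\phi)\big].
\end{equation}
In cylinder coordinates the mean of $\phi$ is a Brownian motion with drift $-Q$. Removing this drift by the Girsanov transform shows that \eqref{diskdef} does not depend on $t$, and that
\begin{equation}\label{diskpath}
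\langle F\rangle_{B_s}=\LF\big[Fe^{-\mu A-\mu_*\cos(s)L}\big],\qquad s\in i\R .
\end{equation}
In the same way, the restriction of $\LF$ to $\D_t$ is $n_tR_t$.

If the states are positive, then by the Kolmogorov extension theorem \eqref{annulus} and \eqref{diskdef} define $\sigma$-finite measures on distributions on the open annulus and the open disk. Their conditional laws in the bulk are those of Liouville theory. Conversely, $h$ is a measurable function of $\phi$ under $R_t$, so $B$ is positive as soon as $\langle F\rangle_B\geq0$ for all continuous observables $F\geq0$.

The next lemma shows in particular that \eqref{diskdef} converges. Let $\cG$ be the set of injective holomorphic maps $g:\D\to\D$ with $g(0)=0$ and $g'(0)>0$. For $g\in\cG$,
\begin{equation}\label{H2}
\frac1{2\pi}\oint_{\partial\D}|g(\zeta)-\zeta|^2|d\zeta|\leq2-2g'(0),
\end{equation}
so $g$ tends to the identity locally uniformly when $g'(0)\to1$.

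\begin{lemma}\label{uniform}
Let $F$ be an observable on the disk and let $t$ be small. There is a constant $C$ such that $R_t[|bF_g|]\leq C\|b\|_{\cK}$ for all $b\in\cK$ and $g\in\cG$. If $F$ is continuous, then $R_t[|b|\,|F_g-F|]\to0$ as $g'(0)\to1$.
\end{lemma}

\begin{proof}
Take $t<\ln2$ such that $F$ depends on a compact subset of $\D_t$. By the Schwarz lemma so does $F_g$. Let $w=-\ln g'(0)\geq0$. Given $h$, the variable $\int(g^*\phi)\chi$ is Gaussian. Since $\chi$ is radial, the mean value property shows that its mean is $c+Q(t-w)$ and that its variance is $v=w-t+v_0$, where $v_0=-\iint\chi(z)\chi(z')\ln|z-z'|>t$. If $p_v$ is the Gaussian density of variance $v$, then
\[
e^{-Qc}\,\P(g^*\phi\in E_M\,|\,h)=e^{\frac{Q^2}2(t-w+v_0)}\int_{-M}^Me^{-Qa}\,p_v(c+Qv_0-a)\,da .
\]
This function of $c$ is bounded in $L^1(dc)\cap L^2(dc)$ uniformly in $w\geq0$, which gives the first claim. For $w\leq1$ it is dominated by a fixed Gaussian function. The second claim follows by dominated convergence.
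\end{proof}

\subsection{The annulus formula}

For $y>0$ let $v^t_y=-\partial_yB^t_{iy}\geq0$, which is defined by inserting $\mu_*\sinh(y)L$ in \eqref{pathint}. Thus $(v_y^t,v^t_{y'})$ is the partition function of the annulus of height $2t$, differentiated once with respect to each boundary parameter.

\begin{theorem}[{\cite[Theorem 1.3]{Wu2}, \cite[Theorem 1.1]{ARS1}}]\label{wu}
There are constants $C(T)>0$ such that
\[
(v_y^t,v^t_{y'})=\int_0^\infty p^2\sin(yp)\sin(y'p)\,\rho_{2t}(dp),\qquad
\rho_T(dp)=\frac{C(T)\,e^{-\gamma^2Tp^2/8}}{\sinh(\pi p)\sinh(\theta p)}\,dp .
\]
\end{theorem}

In \cite{Wu2} the variable of integration is $P=\gamma p/2$, and the integrand contains the product of the FZZ constants at $Q+iP$ and $Q-iP$. By the reflection formula for the Gamma function, this product is a constant times $\cos(yp)\cos(y'p)/(\sinh(\pi p)\sinh(\theta p))$.

\subsection{Quantum disks and lenses}

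A quantum surface is a domain with a field, modulo the changes of coordinates $g^*$. Let $\cS=\R\times(0,\pi)$. We denote by $\cM(W)$ the infinite measure on two-pointed quantum disks $(\cS,\phi,\pm\infty)$ of weight $W$, as defined in \cite{DMS,AHS1}. Let $\LF_\cS^\beta$ be the Liouville field with two insertions of weight $\beta$, transported to $\cS$ so that they lie at $\pm\infty$.

\begin{theorem}[{\cite[Theorem 2.13]{AHS2}, \cite[Theorem 2.2]{AHS1}}]\label{ahs}
Let $W>\gamma^2/2$.
\begin{enumerate}
\item Embed a sample of $\cM(W)$ in $\cS$ and translate it by an amount sampled from Lebesgue measure. The law of the field is a constant multiple of $\LF_\cS^\beta$, where $\beta=Q+\frac\gamma2-\frac W\gamma$.
\item Cut a sample of $\cM(W+\frac{\gamma^2}2)$ by an independent $\SLE_{\gamma^2}(\frac{\gamma^2}2-2;W-2)$ between its marked points. The law of the two pieces is a constant multiple of $\int_0^\infty\cM(\frac{\gamma^2}2;\ell)\times\cM(W;\ell)\,d\ell$, where $\cM(\cdot\,;\ell)$ is the disintegration over the length of the side along the curve. The surface and the curve are recovered by conformal welding of the pieces according to length.
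\end{enumerate}
\end{theorem}

These curves are simple and meet the boundary only at their endpoints. They are locally conformally removable \cite{JS,RS}, so the welding is unique. We call a quantum disk of weight $\gamma^2/2$ a \emph{lens}.

\begin{theorem}[{\cite[Section 7]{AHS1}, \cite[Theorem 1.3]{ARS1}}]\label{lens}
We have $\cM(\frac{\gamma^2}2;\ell)=C\ell^{-1}\mathbf P_\ell$, where $\mathbf P_\ell$ is a probability measure. Under $\mathbf P_\ell$, the area $A$ and the length $\ell'$ of the other side are distributed as the duration and the exit height of a planar Brownian motion started from $(\ell,0)$ and conditioned to leave the first quadrant through the vertical axis. Per unit time, its coordinates have variance $2/\sin\theta$ and correlation $-\cos\theta$. In particular $\xi=\ell'/\ell$ satisfies $\mathbf P_\ell(\xi>a)=(1+a^{4/\gamma^2})^{-1}$.
\end{theorem}

We will need the following properties of the partition function of a lens. They are proved in the appendix.

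\begin{proposition}\label{zprop}
There is a function $z_s(r)$ of $r>0$, even and entire in $s$ and independent of $\mu$, such that:
\begin{enumerate}
\item[(i)] For $s\in i\R$, $z_s(\mu_*\ell)=\mathbf P_\ell[e^{-\mu A-\mu_*\cos(s)\ell'}]$.
\item[(ii)] Every point of $(-\pi-\theta,\pi+\theta)$ has a complex neighbourhood on which $|z_s(r)|\leq Ce^{ar}$ for some $a<1$.
\item[(iii)] For $u\in(0,\theta)$ there is $C_0$ such that $0<z_{\pi-u}(r)\leq z_{\pi+u}(r)\leq e^{C_0r}$. Moreover $z_{\pi+u}(r)-z_{\pi-u}(r)=O(r^{4/\gamma^2})$ as $r\to0$.
\item[(iv)] $z_{\pi+\theta/2}(r)\geq e^{r\cos(\theta/2)}$.
\end{enumerate}
\end{proposition}

\section{Cardy states}\label{cardy}

\subsection{Analytic continuation}

\begin{proposition}\label{continuation}
The states \eqref{pathint} extend uniquely to boundary states $B_s$, $s\in\C$, such that $s\mapsto B^t_s-B_0^t$ is an entire function with values in $\cH$. This function is even. The formula \eqref{diskpath} converges and remains true for $s\in(-\pi,\pi)$.
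\end{proposition}

\begin{proof}
Integrating Theorem \ref{wu} in $y$ and $y'$ gives
\[
(B^t_{iy}-B_0^t,\,B^t_{iy'}-B^t_0)=\int_0^\infty(\cos yp-1)(\cos y'p-1)\,\rho_{2t}(dp).
\]
The functions $\cos yp-1$ span a dense subspace of $L^2(\rho_{2t})$. Indeed, if $f$ is orthogonal to all of them, two derivatives in $y$ show that the cosine transform of $p^2f\rho_{2t}$ vanishes. Hence there is a linear isometry $J_t:L^2(\rho_{2t})\to\cH$, commuting with complex conjugation, such that $J_t(\cos yp-1)=B^t_{iy}-B^t_0$. We set
\begin{equation}\label{defB}
B_s^t=B_0^t+J_t(\cosh sp-1).
\end{equation}
This is even in $s$, and entire thanks to the Gaussian decay of $\rho_{2t}$. The relation $S_{t'}B_s^t=B_s^{t+t'}$ extends from $i\R$ to $\C$.

Let $F\geq0$ be an observable. As a function of $\mu_\partial=\mu_*\cos s$, the right side of \eqref{diskpath} is the Laplace transform of a finite positive measure. The left side is even and entire in $s$, so it continues this function analytically to $\C\setminus(-\infty,-\mu_*]$. By Landau's theorem, the Laplace transform of a positive measure is singular at its abscissa of convergence \cite[Chapter II, Theorem 5b]{Widder}. It therefore converges for $\mu_\partial>-\mu_*$.
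\end{proof}

From now on we write $\langle\cdot\rangle_s$ and $\langle\cdot\rangle_{s,s'}$ for the disk and annulus functionals of the states $B_s$ and $B_{s'}$. On each observable they are entire functions of $\Delta(s)$ and $\Delta(s')$. The ZZ states are
\[
B_{(m,n)}=B_{m\pi+n\theta}-B_{m\pi-n\theta},\qquad B^t_{(m,n)}=J_t\big(2\sinh(m\pi p)\sinh(n\theta p)\big).
\]

\subsection{Main results}

\begin{theorem}[Positivity is equivalent to unitarity]\label{main}
Let $\gamma\in(0,2)$ and $\mu>0$.
\begin{enumerate}
\item The state $B_s$ is positive if and only if $\Delta(s)\geq0$, that is $s\in\mathcal U$. In this case $\langle\cdot\rangle_s$ is a M\"obius invariant measure on distributions on $\D$.
\item On any annulus, $\langle\cdot\rangle_{s,s'}$ is a positive measure if and only if $s,s'\in\mathcal U$.
\item The state $B_{(1,1)}$ is positive. If $(m,n)\neq(1,1)$, no non-zero multiple of $B_{(m,n)}$ is positive.
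\end{enumerate}
\end{theorem}

\begin{theorem}[The second sheet]\label{infinite}
Let $0<u<\theta$. Then $B^\infty_u=B_{\pi+u}-B_{\pi-u}$ is a non-zero positive boundary state. Under the associated measure on the disk, $A=\infty$ almost everywhere. The same is true on an annulus with any positive state on the other boundary. Thus on the disk
\[
\mathbf 1_{\{A<\infty\}}\langle\cdot\rangle_{\pi+u}=e^{-\mu A-\mu_*\cos(\pi+u)L}\,\LF,\qquad
\mathbf 1_{\{A=\infty\}}\langle\cdot\rangle_{\pi+u}=\langle\cdot\rangle_{B_u^\infty}.
\]
\end{theorem}

\subsection{Unitarity is necessary}\label{necessity}

We test the states against the non-negative functions $v_y^t=J_t(p\sin yp)$. Let $y'\to\infty$ in
\[
(B_0^t-B^t_{iy'},v_y^t)=\int_0^\infty(1-\cos y'p)\,p\sin(yp)\,\rho_{2t}(dp),
\]
using monotone convergence on the left and the Riemann--Lebesgue lemma on the right. Together with \eqref{defB} this gives
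\begin{equation}\label{test}
(B^t,v_y^t)=\int_0^\infty f(p)\,p\sin(yp)\,\rho_{2t}(dp),
\end{equation}
where $f(p)=\cosh sp$ if $B=B_s$, and $f(p)=2\sinh(m\pi p)\sinh(n\theta p)$ if $B=B_{(m,n)}$.

Suppose that $s>\pi+\theta$ in the first case, or that $(m,n)\neq(1,1)$ in the second. Then $f(p)/(\sinh(\pi p)\sinh(\theta p))\sim2e^{2\lambda p}$ as $p\to\infty$, for some $\lambda>0$. Put $a=\gamma^2t/4$ and $y=ka$, with $k>0$ fixed. The change of variable $p=\lambda/a+x/\sqrt a$ shows that, as $t\to0$,
\[
(B^t,v_y^t)=C(2t)\,\frac{2\lambda}a\sqrt{\frac\pi a}\;e^{\lambda^2/a}\big(\sin(k\lambda)+o(1)\big).
\]
Both signs occur as $k$ varies, so the real function $B^t$ changes sign for all small $t$. Moreover, if $B_s^t$ is real then $J_t(\im\cosh sp)=0$, which forces $s^2\in\R$. This proves the negative statements of parts 1 and 3.

Now suppose that $\langle\cdot\rangle_{s,s'}$ is positive, and let $t<T/2$. For the process started from $\mathsf m$, the law of $(h_t,h_{T-t})$ is equivalent to $\mathsf m\otimes\mathsf m$ by Kakutani's theorem. Hence $B^t_s(h)B^t_{s'}(h')\geq0$ almost everywhere. Neither factor is zero, because $B_0^t\notin\cH$. So $B^t_s=\zeta|B_s^t|$ for a constant $\zeta$ of modulus one. If $\zeta\neq1$, then $|B_s^t-B_0^t|\geq\epsilon B_0^t$ for some $\epsilon>0$, which contradicts $B_0^t\notin\cH$. Thus $B_s$ is positive and $s\in\mathcal U$, and likewise $s'\in\mathcal U$.

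\section{Positivity in the unitary range}\label{positivity}

\subsection{Covering the boundary with lenses}

Let $N\geq4$ be even and let $x_1,\dots,x_N\in\partial\D$ be in counterclockwise order, with indices taken modulo $N$. Let $I_j$ be the arc from $x_j$ to $x_{j+1}$, and let $\ell_j=M_\phi^\partial(I_j)$.

To \emph{attach a lens} to $I_j$ means to weight the law of $\phi$ by $\ell_j^{-1}$, sample a lens from $\mathbf P_{\ell_j}$, and weld it along $I_j$. We map the welded surface onto $\D$ in such a way that the inclusion $g$ of the old disk in the new one belongs to $\cG$. The new field $\phi^+$ then satisfies $g^*\phi^+=\phi$.

For a simple curve $\eta$ joining $-\infty$ to $+\infty$ in $\cS$, let $\psi_\eta$ be the conformal map from the region below $\eta$ onto $\cS$ which fixes $0$ and $\pm\infty$. Let $\mathsf K_W$ be the law of the curve of Theorem \ref{ahs}, with the lens above it, weighted by $\psi'_\eta(0)$. We write $\mathsf K=\mathsf K_{2+\gamma^2/2}$.

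\begin{lemma}\label{one}
Let $\beta\in\{0,\frac\gamma2,\gamma\}^N$ with $\beta_j=\beta_{j+1}>0$, and let $\beta^+$ be obtained by lowering these two weights by $\frac\gamma2$. Sample $\phi$ from $\LF^{\beta,x}$ and attach a lens to $I_j$. Then the law of $(g,\phi^+)$ is of the form
\[
K(dg)\,\LF^{\beta^+,g(x)}(d\phi^+).
\]
If $\beta^+=0$, then $K$ is a constant multiple of the image of $\mathsf K$ by a map $\eta\mapsto g$. The new disk, the lens and the origin are then conformally equivalent to $\cS$, the region above $\eta$ and the point $\psi_\eta^{-1}(i\omega)$, where $\omega\in(0,\pi)$ depends only on $I_j$.
\end{lemma}

\begin{proof}
We use the method of changing insertion weights of \cite[Section 4]{AHS2}. Map the old disk to $\cS$ so that $I_j$ becomes the upper side and the origin becomes a point $i\omega$.

Suppose first that the other weights are zero. Let $W=\gamma(Q+\frac\gamma2-\beta_j)\in\{2,2+\frac{\gamma^2}2\}$. In part 2 of Theorem \ref{ahs}, embed the whole surface in $\cS$ and mark a point $a$ of the lower side according to Lebesgue measure. By part 1, the law of the field and the curve, recentred at $a$, is a multiple of $\LF_\cS^{\beta_j-\gamma/2}\otimes\SLE$. When the lower piece is embedded in $\cS$, the marked point has position $\psi_\eta(a)$. After weighting by $\psi'_\eta(a)$, this position is distributed according to Lebesgue measure. By part 1 again and Theorem \ref{lens}, the recentred lower piece and the lens then have a law proportional to $\ell_j^{-1}\LF^{\beta_j}_\cS\otimes\mathbf P_{\ell_j}$. In other words, attaching a lens to $\LF_\cS^{\beta_j}$ produces a multiple of $\mathsf K_W(d\eta)\,\LF_\cS^{\beta_j-\gamma/2}(d\phi^+)$.

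The other marked points $x_i$ lie on the lower side. To insert them, weight both descriptions by $\prod_ie^{\frac{\beta_i}2\phi_\epsilon(x_i)}$, where $\phi_\epsilon(x_i)$ is the average of $\phi$ on the semicircle of radius $\epsilon$ around $x_i$. Let $\mathcal F_\epsilon$ be generated by the lens and by $\phi$ outside these half-disks. The welding only uses the lens and the length measure of the upper side, so $\eta$ is $\mathcal F_\epsilon$-measurable.

On $\mathcal F_\epsilon$, the Girsanov transform and the mean value property show that the weighting adds the insertions $(\beta_i,x_i)$ to $\phi$, up to a constant factor. Given $\eta$, the map $\psi_\eta^{-1}$ extends holomorphically across the lower side by reflection. The same computation therefore shows that the weighting adds the insertions $(\beta_i,\psi_\eta^{-1}(x_i))$ to $\phi^+$, up to a factor depending on $\eta$. This proves an identity of the required form on each $\mathcal F_\epsilon$. Comparing two values of $\epsilon$ on the smaller $\sigma$-field shows that the resulting measure on $\eta$ does not depend on $\epsilon$. So the identity holds on the $\sigma$-field generated by all the $\mathcal F_\epsilon$, which is the full one.

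Finally we return to $\D$ by a conformal map which depends only on $\eta$. By (F2) this introduces a factor depending on $\eta$, and this factor is constant if $\beta^+=0$.
\end{proof}

\begin{proposition}\label{all}
Sample $\phi$ from $\LF^{\gamma,x}$ and attach conditionally independent lenses to all the arcs $I_1,\dots,I_N$. Then the law of $(g,\phi^+)$ is $K_x(dg)\,\LF(d\phi^+)$, where $K_x$ is a finite non-zero measure on $\cG$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{one} to the even arcs one after the other, which lowers every weight to $\gamma/2$, and then to the odd arcs, which lowers every weight to $0$. This gives the product form.

To see that $K_x$ is finite, let $\mathcal E$ be the event that the three arcs of $\partial\D$ between $g(x_1)$, $g(x_2)$ and $g(x_3)$ have $\phi^+$-length in $[1/k,k]$. By (F2), the $\LF$-measure of $\mathcal E$ does not depend on $g$, and it is positive for $k$ large. It suffices to show that $\mathcal E$ has finite measure in the welding description.

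Write $\ell_j=e^{\gamma c/2}\bar\ell_j$, and let $\ell_j\xi_j$ be the outer length of the $j$-th lens. The three lengths are $\ell_1\xi_1$, $\ell_2\xi_2$ and $\sum_{j\geq3}\ell_j\xi_j$. After the weighting by $\prod\ell_j^{-1}$, the density of $c$ is $e^{-Qc}$. Put $q=2Q/\gamma=1+4/\gamma^2$. Integrating over $c$, and bounding the minimum of the three lengths by their geometric mean, we find that the measure of $\mathcal E$ is at most
\[
C\,\E[\xi^{q/3}]^3\sum_{j\geq3}\E\Big[(\bar\ell_1\bar\ell_2\bar\ell_j)^{q/3}\prod_{i=1}^N\bar\ell_i^{\,-1}\Big].
\]
The first expectation is finite because $q/3<4/\gamma^2$. In the others, the positive exponents add up to at most $\max(q-3,0)<4/\gamma^2-1$. They are finite by (F4) and H\"older's inequality.
\end{proof}

We now choose the marked points. By Proposition \ref{continuation}, $\LF[\mathbf 1_{E_M}L^Ne^{-\mu A+a\mu_*L}]$ is finite for $a<1$. By (F3), almost every $x$ therefore satisfies
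\begin{equation}\label{expmoment}
\LF^{\gamma,x}\big[\mathbf 1_{E_M}e^{-\mu A+a\mu_*L}\big]<\infty\qquad\text{for all }M\text{ and all }a<1.
\end{equation}
This condition does not depend on $\mu$, as one sees by adding a constant to $\phi$. For each even $N$ we fix such an $x$ for which all arcs $I_j$ have Euclidean length at most $4\pi/N$, and we set
\[
K_N=\frac{K_x}{K_x(\cG)},\qquad\Lambda_N=\frac1{K_x(\cG)}\prod_{j=1}^N\ell_j^{-1}\;\LF^{\gamma,x}.
\]
Thus $\Lambda_N$ is the law of $g^*\phi^+$ under $K_N\otimes\LF$.

\subsection{The lenses are small}

Let $I_j^+$ be the arc of $\partial\D$ from $g(x_j)$ to $g(x_{j+1})$. It is the outer side of the $j$-th lens, and $|I_j^+|$ denotes its Euclidean length.

\begin{proposition}\label{small}
Under $K_N$, we have $g'(0)\to1$ and $\max_j|I_j^+|\to0$ in probability as $N\to\infty$. Moreover, for all $M$ and $\delta>0$,
\begin{equation}\label{smalllength}
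\sup_N\Lambda_N(E_M)<\infty,\qquad\Lambda_N\big(E_M\cap\{\max_j\ell_j>\delta\}\big)\to0 .
\end{equation}
\end{proposition}

\begin{proof}
The lenses interact under $K_N$, but any one of them can be attached last, and the conditional law of the last lens is known.

\medskip\noindent\textbf{Step 1: most lenses have small diameter.}
Two orders of attachment give surfaces which differ by a homeomorphism that is conformal off the welding curves. By removability they give the same $(g,\phi^+)$. The proof of Proposition \ref{all} may start with either parity and use any order within each parity. So for each $j$ we may attach the $j$-th lens last, and this step has $\beta^+=0$. Since $K_x$ is finite, so is $\mathsf K$. By Lemma \ref{one}, conditionally on the previous steps, the $j$-th lens is described by a number $\omega$ and by a curve $\eta$ whose law is the normalized measure $\mathsf K^\#$.

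Map $\cS$ to $\D$, sending $\psi_\eta^{-1}(i\omega)$ to $0$. Let $d(\eta,\omega)$ be the diameter of the image of the region above $\eta$. The image of the upper side has length $w(\eta,\omega)=2\im\psi_\eta^{-1}(i\omega)$. For fixed $\eta$, the function $w$ is continuous and positive on $(0,\pi]$. As $\omega\to0$ we have $d(\eta,\omega)\to0$, because $\psi_\eta^{-1}(i\omega)$ tends to the boundary point $0$, which is at positive distance from the region above $\eta$. Therefore, for each $\delta>0$,
\[
\epsilon(w_0):=\mathsf K^\#\big(\exists\,\omega:\ w(\eta,\omega)\leq w_0\text{ and }d(\eta,\omega)>\delta\big)\underset{w_0\to0}{\longrightarrow}0 .
\]
Let $N_\delta$ be the number of lenses of diameter larger than $\delta$. Since $\sum_j|I_j^+|=2\pi$, we have $K_N[N_\delta]\leq2\pi/w_0+N\epsilon(w_0)$. Hence $N_\delta/N\to0$ in probability.

\medskip\noindent\textbf{Step 2: the map $g$.}
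If $\zeta\in I_j$ and the $j$-th lens has diameter at most $\delta$, then $|g(\zeta)-g(x_j)|\leq\delta$. So the harmonic measure of $\partial g(\D)\cap(1-\delta)\D$, seen from $0$ in $g(\D)$, is at most $2N_\delta/N$. If $g(\D)$ does not contain $(1-2\delta)\D$, the Beurling projection theorem bounds this harmonic measure from below by a positive function of $\delta$. Hence $g'(0)\geq1-2\delta$ with probability tending to one.

By \eqref{H2}, all $\zeta\in\partial\D$ outside a set whose measure tends to $0$ in probability are then within $2\delta$ of one of the points $g(x_j)$. Since $\delta$ is arbitrary, $\max_j|I^+_j|\to0$.

\medskip\noindent\textbf{Step 3: quantum lengths.}
The first bound in \eqref{smalllength} is Lemma \ref{uniform} with $b=n_t$. Given $\phi$, the lens attached to the longest arc has $\xi>1$ with probability $\frac12$. If $F\geq\mathbf 1_{E_M}$ is a continuous observable, the second quantity in \eqref{smalllength} is therefore at most
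\[
2\int K_N(dg)\,\LF\big[|F_g-F|\big]+2\int K_N(dg)\,\LF\big[F\,\mathbf 1_{\{\max_jM^\partial_{\phi^+}(I_j^+)>\delta\}}\big].
\]
The first term tends to $0$ by Lemma \ref{uniform}. The second tends to $0$ because $M^\partial_{\phi^+}$ has no atoms.
\end{proof}

\subsection{Proof of positivity}

\begin{proposition}\label{identity}
For every observable $F$ on the disk and every real $s$ with $|s|<\pi+\theta$,
\begin{equation}\label{key}
\int K_N(dg)\,\langle F_g\rangle_s=\Lambda_N\Big[Fe^{-\mu A}\prod_{j=1}^Nz_s(\mu_*\ell_j)\Big].
\end{equation}
Both sides are bounded in $N$. If $F$ is continuous, they converge to $\langle F\rangle_s$ as $N\to\infty$.
\end{proposition}

\begin{proof}
Take first $s\in i\R$. By \eqref{diskpath}, the left side is the integral under $K_N\otimes\LF$ of $F(g^*\phi^+)$ times the weight \eqref{weight} of $\phi^+$. The welding curves carry no area, since they are independent of $\phi^+$ and have zero Lebesgue measure. So the area of $\phi^+$ is the area of $\phi$ plus those of the lenses, and its boundary length is the sum of their outer lengths. Integrating out the lenses with Proposition \ref{all} and Proposition \ref{zprop} (i) gives \eqref{key}.

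The left side is entire in $s$, by Proposition \ref{continuation} and the uniform bound of Lemma \ref{uniform}. For the right side, note that on $E_M$ the constant $c$ is within $M$ of a Gaussian variable. By (F4), $\prod_j\ell_j^{-1}$ therefore has moments of all orders under $\mathbf 1_{E_M}\LF^{\gamma,x}$. H\"older's inequality and \eqref{expmoment} give
\[
\Lambda_N\big[\mathbf 1_{E_M}e^{-\mu A+a\mu_*L}\big]<\infty\qquad\text{for all }a<1 .
\]
By Proposition \ref{zprop} (ii), the right side of \eqref{key} is then holomorphic on a connected neighbourhood of $(-\pi-\theta,\pi+\theta)$. This neighbourhood contains a segment of $i\R$, so the two sides agree on all of it. The last two claims follow from Lemma \ref{uniform} and Proposition \ref{small}.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
For $s\in i\R\cup(-\pi,\pi)$ the state $B_s$ is positive by \eqref{diskpath}. Let $0<u<\theta$ and let $F\geq0$ be a continuous observable. Propositions \ref{identity} and \ref{zprop} (iii) give
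\[
\langle F\rangle_{\pi+u}-\langle F\rangle_{\pi-u}=\lim_{N\to\infty}\Lambda_N\Big[Fe^{-\mu A}\Big(\prod_jz_{\pi+u}(\mu_*\ell_j)-\prod_jz_{\pi-u}(\mu_*\ell_j)\Big)\Big]\geq0 .
\]
So $B_u^\infty$ and $B_{\pi+u}$ are positive. By continuity in $u$, so are $B_\pi$, $B_{\pi+\theta}$ and $B_{(1,1)}$. Since $B_s$ is even in $s$, this covers $\mathcal U$. Positivity on the annulus follows from \eqref{annulus}.

Finally let $g$ be a M\"obius map. If $F$ and $F_g$ are both observables, then $\langle F_g\rangle_s=\langle F\rangle_s$ for $s\in i\R$ by (F2), hence for all $s$. This applies to any observable multiplied by the indicator of $\{g^*\phi\in E_M\}$. Letting $M\to\infty$ proves the invariance of the measure.
\end{proof}

\subsection{The new surfaces have infinite area}

\begin{proof}[Proof of Theorem \ref{infinite}]
We have seen that $B^\infty_u$ is positive, and it is non-zero because $J_t$ is an isometry. Write
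\[
D_N=\prod_jz_{\pi+u}(\mu_*\ell_j)-\prod_jz_{\pi-u}(\mu_*\ell_j),\qquad\text{so that}\quad0\leq D_N\leq e^{C_0\mu_*L}.
\]
Choose $k>1$ with $k\cos(\theta/2)\geq C_0+1$ and let $\mu'=k^2\mu$, so that $\mu_*'=k\mu_*$. Let $F\geq0$ be a continuous observable.

The difference of the identities \eqref{key} at $\pi+u$ and $\pi-u$ is an equality between two positive measures which are finite on each $E_M$. We may therefore apply it to $Fe^{-(\mu'-\mu)A}$. The area of $g^*\phi$ is at most that of $\phi$, so
\begin{equation}\label{areabound}
\int K_N(dg)\,\big\langle F_g\,e^{-(\mu'-\mu)A}\big\rangle_{B_u^\infty}\leq\Lambda_N\big[Fe^{-\mu'A}D_N\big].
\end{equation}
By Lemma \ref{uniform} and Proposition \ref{small}, the left side converges to $\langle Fe^{-(\mu'-\mu)A}\rangle_{B^\infty_u}$. We show that the right side tends to $0$, by splitting it into three parts according to two numbers $R,\delta>0$.

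Apply Proposition \ref{identity} with cosmological constant $\mu'$ and $s=\pi+\theta/2$. By Proposition \ref{zprop} (iv),
\[
\sup_N\Lambda_N\big[Fe^{-\mu'A}e^{(C_0+1)\mu_*L}\big]<\infty .
\]
So the event $\{L>R\}$ contributes at most $Ce^{-\mu_*R}$, uniformly in $N$. On $\{L\leq R,\ \max_j\ell_j>\delta\}$ the integrand is bounded, and the contribution tends to $0$ by \eqref{smalllength}. On $\{L\leq R,\ \max_j\ell_j\leq\delta\}$, with $\delta\leq1$, Proposition \ref{zprop} (iii) gives
\[
D_N\leq e^{C_0\mu_*R}\sum_j(z_{\pi+u}-z_{\pi-u})(\mu_*\ell_j)\leq C_R\,\delta^{4/\gamma^2-1},
\]
and $\Lambda_N[F]$ is bounded in $N$. We let $N\to\infty$, then $\delta\to0$, then $R\to\infty$. This gives $\langle Fe^{-(\mu'-\mu)A}\rangle_{B_u^\infty}=0$ for all $F$, so $A=\infty$ almost everywhere.

The area of $\D_t$ is finite, so it is the collar of width $t$ which has infinite area. Given $h_t$, this collar has the same conditional law on the annulus as on the disk, which proves the claim for the annulus. The decomposition of $\langle\cdot\rangle_{\pi+u}$ follows from \eqref{diskpath} at $s=\pi-u$ and from (F1).
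\end{proof}

We expect the area to blow up only on a random Cantor subset of the boundary, and the measures to be Markovian across curves which end on the boundary. Neither statement is proved here.

\subsection{Partition functions and Virasoro characters}

Cardy's labelling is defined by the annulus which has the vacuum state on one side. We check that our states carry the labels \eqref{param}. Let
\[
\mathrm{ch}_\Delta(q)=q^{\Delta-c_L/24}\prod_{n\geq1}(1-q^n)^{-1}
\]
be the character of the Verma module of weight $\Delta$. The character of the vacuum representation is $\mathrm{ch}_0-\mathrm{ch}_1$.

\begin{corollary}
Consider the annulus of radii $1$ and $\tau$, and let $q=e^{-2\pi^2/\ln\tau}$. For $s\in\mathcal U$, the positive measure with boundary states $B_{(1,1)}$ and $B_s$ is finite, with total mass
\[
2\sqrt2\,\pi\,\tau^{-1/12}\,\mathrm{ch}_{\Delta(s)}(q).
\]
With $B_{(1,1)}$ on both boundaries, the total mass is $2\sqrt2\,\pi\,\tau^{-1/12}(\mathrm{ch}_0-\mathrm{ch}_1)(q)$.
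\end{corollary}

\begin{proof}
Let $T=\ln\tau=2t$. We first compute $C(T)$ by letting $y\to\infty$ in \eqref{test} with $B=B_0$. The right side is a Dirichlet integral and tends to $C(T)/(2\theta)$. On the left we shift $c$ by $-\frac2\gamma\ln\cosh y$. The area and the length of the other boundary disappear in the limit, and the integral over $c$ gives $\frac2\gamma\int n_t^2\,d\P_{\mathbb T}$. By \eqref{nt}, $C(T)=\pi\gamma\prod_n(1-e^{-2nT})^{-1}$.

The total mass is $(B^t_{(1,1)},B^t_s)$. Since $B^t_{(1,1)}\geq0$, the argument leading to \eqref{test} applies with $B^t_{(1,1)}$ in place of $v_y^t$ and gives
\[
(B^t_{(1,1)},B^t_s)=C(T)\int_\R\cosh(sp)\,e^{-\gamma^2Tp^2/8}dp=\frac{2\sqrt2\,\pi\sqrt{\pi/T}}{\prod_n(1-e^{-2nT})}\;q^{\Delta(s)-Q^2/4}.
\]
The modular relation of the Dedekind function reads
\[
\sqrt{T/\pi}\;e^{-T/12}\prod_n(1-e^{-2nT})=q^{1/24}\prod_n(1-q^n),
\]
and the first formula follows. The second is its difference at $s=\pi+\theta$ and $s=\pi-\theta$, where $\Delta=0$ and $\Delta=1$.
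\end{proof}

\section{Appendix}

We prove Proposition \ref{zprop}. Let
\[
k(x)=\frac{\pi}{4\theta\cosh^2(\pi x/2\theta)} .
\]
This function has period $2i\theta$, has double poles at the odd multiples of $i\theta$, decays like $e^{-\pi|\re x|/\theta}$, and has integral $1$ over $\R$. We define
\begin{equation}\label{defz}
z_s(r)=\int_\Gamma e^{-r\cosh(x+is)}k(x)\,dx,
\end{equation}
where $\Gamma$ goes from $-\infty-i\re s$ to $+\infty-i\re s$ and meets the imaginary axis only at $0$. The ends of $\Gamma$ can be moved vertically by less than $\pi/2$, so $z_s(r)$ is entire in $s$. It is even in $s$ because $k$ is even.

\subsection{Brownian motion in a cone}

The linear map $(a,b)\mapsto\mu_*(a+be^{i\theta})$ and the multiplication of time by $2\mu$ turn the process of Theorem \ref{lens} into a standard Brownian motion $Z$ in the cone $\{0<\arg Z<\theta\}$. Let $\sigma$ be its exit time, and set
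\[
U_s(r,\omega)=\E_{re^{i\omega}}\big[e^{-\sigma/2-|Z_\sigma|\cos s}\,\mathbf 1_{\{\arg Z_\sigma=\theta\}}\big].
\]
The event in the indicator has probability $\omega/\theta$. So, with $r=\mu_*\ell$,
\begin{equation}\label{conelimit}
\mathbf P_\ell\big[e^{-\mu A-\mu_*\cos(s)\ell'}\big]=\lim_{\omega\to0}\frac\theta\omega\,U_s(r,\omega).
\end{equation}
This holds in $(0,\infty]$ for every real value of $\cos s$. Indeed, by the boundary Harnack principle, the Poisson kernel of the killed motion at $re^{i\omega}$, divided by $\omega$, is comparable for small $\omega$ to the one at $re^{i\theta/2}$, uniformly in the exit point.

For $s\in i\R$ we claim that
\[
U_s(r,\omega)=\int_\R e^{-r\cosh(x+is)}k_\omega(x)\,dx,\qquad k_\omega(x)=\frac{\sin(\pi\omega/\theta)}{2\theta\,(\cosh(\pi x/\theta)+\cos(\pi\omega/\theta))}.
\]
The function $k_\omega(x)$ is the Poisson kernel of a strip and is harmonic in $(x,\omega)$. The exponential is annihilated by $(r\partial_r)^2-\partial_x^2-r^2$. So the integral is a bounded function on the cone which equals its own Laplacian. Its boundary values are $0$ and $e^{-r\cos s}$, and the claim follows from the Feynman--Kac formula. Since $\theta k_\omega/\omega\to k$, this proves (i). By Landau's theorem, (i) extends to $s\in(-\pi,\pi)$. In particular $z_s>0$ there.

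\subsection{Growth of $z_s$}

If $|\re s|\leq\theta$, we can replace $\Gamma$ by a line $\im x=-b$ with $|b|<\theta$ and $|\re s-b|<\pi/2$. On this line $\re\cosh(x+is)\geq0$. Hence $z_s(r)$ is bounded in $r$, locally uniformly in $s$. Since $\pi/\theta>1$, we also get $z_s(r)=1+O(r)$.

Next write $z_{s+\theta}$ and $z_{s-\theta}$ in the variable $x+i(s\pm\theta)$. The two integrands coincide, by periodicity of $k$, and the two contours pass on either side of the double pole at $is$. The residue gives
\begin{equation}\label{shift}
z_{s+\theta}(r)-z_{s-\theta}(r)=2\theta\,r\sin(s)\,e^{-r\cos s}.
\end{equation}
For $0\leq\re s<\pi+\theta$, iterating \eqref{shift} writes $z_s$ as a bounded function plus finitely many terms $2\theta r\sin(s')e^{-r\cos s'}$, with $\im s'=\im s$ and $0<\re s'\leq\re s-\theta<\pi$. This proves (ii). It also shows that $z_{\pi+u}(r)=1+O(r)$ as $r\to0$, whence $z_{\pi+u}(r)\leq e^{C_0r}$.

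\subsection{The second sheet}

Let $0<u<\theta$. In \eqref{defz}, the functions $z_{\pi+u}$ and $z_{\pi-u}=z_{u-\pi}$ have the same integrand $e^{r\cosh(x+iu)}k(x)$. The difference of their contours consists of a contour from $+\infty+i(\pi-u)$ to $+\infty-i(\pi+u)$, which we push into $\{\re x>0\}$, and of its mirror image, which contributes the complex conjugate. For $\re x>0$,
\[
k(x)=\frac\pi\theta\sum_{n\geq1}(-1)^{n-1}n\,e^{-n\pi x/\theta}.
\]
Schl\"afli's formula $I_\nu(r)=\frac1{2\pi i}\int_{\infty-i\pi}^{\infty+i\pi}e^{r\cosh w-\nu w}dw$ for the modified Bessel function then gives, with $\alpha=\theta-u$,
\begin{equation}\label{bessel}
z_{\pi+u}(r)-z_{\pi-u}(r)=\frac{4\pi^2}\theta\sum_{n\geq1}n\sin\Big(\frac{n\pi\alpha}\theta\Big)I_{n\pi/\theta}(r).
\end{equation}
This is $O(r^{\pi/\theta})=O(r^{4/\gamma^2})$ as $r\to0$.

Let $\P^\alpha$ be the law of Brownian motion with drift $e^{i\alpha}$. The process $(1-t)Z_{t/(1-t)}$ is a Brownian bridge of duration $1$ from $Z_0$ to $e^{i\alpha}$, and it stays in the cone if and only if $Z$ does. The probability of this event is the ratio of the Dirichlet heat kernel of the cone to the free heat kernel. The classical series for the former \cite{BS} gives
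\[
\P^\alpha_{re^{i\omega}}(\sigma=\infty)=\frac{4\pi}\theta\,e^{-r\cos(\omega-\alpha)}\sum_{n\geq1}I_{n\pi/\theta}(r)\sin\Big(\frac{n\pi\omega}\theta\Big)\sin\Big(\frac{n\pi\alpha}\theta\Big).
\]
Comparing with \eqref{bessel}, we obtain
\begin{equation}\label{escape}
z_{\pi+u}(r)-z_{\pi-u}(r)=e^{r\cos\alpha}\lim_{\omega\to0}\frac\theta\omega\,\P^\alpha_{re^{i\omega}}(\sigma=\infty)\geq0,
\end{equation}
which completes the proof of (iii).

For (iv) take $u=\alpha=\theta/2$. On $\{\arg Z_\sigma=\theta\}$, the quantity $|Z_\sigma|\cos(\theta/2)$ is the scalar product of $Z_\sigma$ with $e^{i\alpha}$. By the Girsanov transform,
\[
U_{\pi-\theta/2}(r,\omega)=e^{r\cos(\omega-\alpha)}\,\P^\alpha_{re^{i\omega}}(\sigma<\infty,\ \arg Z_\sigma=\theta).
\]
Adding \eqref{conelimit} and \eqref{escape} gives
\[
z_{\pi+\theta/2}(r)=e^{r\cos(\theta/2)}\lim_{\omega\to0}\frac\theta\omega\,\P^\alpha_{re^{i\omega}}(Z\text{ does not leave the cone through }\R_+).
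\]
Below the bisector of the cone, $\arg Z$ has drift $\sin(\theta/2-\arg Z)/|Z|\geq0$. By optional stopping, $Z$ reaches the bisector before $\R_+$ with probability at least $2\omega/\theta$. From the bisector it leaves through $\R_+$ with probability at most $\frac12$, by symmetry. The limit above is therefore at least $1$, which proves (iv). \qed

\end{document}
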